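\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newtheorem{Theorem}{Theorem}
\newtheorem{Definition}{Definition}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}
\newtheorem{Remark}{Remark}

\begin{document}
\title{Small-time global controllability of the density-dependent Navier--Stokes equations by means of sources and sinks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Since the works of Coron, Fursikov and Imanuvilov in the 1990s, it is known that a homogeneous viscous fluid on a torus can be brought to rest, in any time, by a force acting in any open set. Their method breaks down when the density is not constant.

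In this paper we prove the corresponding result for the density-dependent incompressible Navier--Stokes equations in two and three dimensions. Every smooth state with positive density can be driven exactly to rest, with constant density, in any time and by controls localized in any open set. No smallness is assumed. We also prove approximate controllability to arbitrary states. The proof relies on \textit{a priori} bounds of the vorticity in very fast potential flows, and on a cloud of small sources of homogeneous fluid.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper deals with a viscous incompressible fluid of variable density, on which one may act only in a small region.

More precisely, let $d\in\{2,3\}$, let $\T^d=\R^d/\mathbb Z^d$ and let $\cO\subset\T^d$ be open and non-empty. The density $\rho>0$, the velocity $u$ and the pressure $p$ satisfy
\begin{subequations}\label{NS}
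\begin{align}
\partial_t\rho+u\cdot\nabla\rho&=m &&\text{in }(0,T)\times\T^d,\\
\rho(\partial_tu+u\cdot\nabla u)-\Delta u+\nabla p&=f &&\text{in }(0,T)\times\T^d,\\
\div u&=0 &&\text{in }(0,T)\times\T^d,\\
(\rho,u)(0,\cdot)&=(\rho^{in},u^{in}) &&\text{in }\T^d.
\end{align}
\end{subequations}
The controls $m$ and $f$ must vanish outside $\cO$. We ask whether arbitrarily large data can be driven to rest in an arbitrarily short time.

\begin{Remark}
When $m=0$ the distribution function of $\rho$ is conserved, so $m$ is needed to reach a constant density. Seen from outside $\cO$, it prescribes the density of the entering fluid.
\end{Remark}

\subsection{Transport of the density}

To change the density everywhere, every particle has to visit $\cO$. For a homogeneous fluid, Coron's return method \cite{Co} achieves this with a fast potential flow. When the density varies, such flows are in general no longer solutions, since they create vorticity through the baroclinic term $\rho^{-2}\nabla\rho\times\nabla p$. This term scales like the inertia, so it cannot be made small by going faster. In three dimensions one must also prevent the resulting large flow from becoming singular.

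\subsection{Transport of the vorticity}

Our starting point is the way in which Bravin and Sueur \cite{BS} treat Yudovich's model of sources and sinks \cite{Yu}. Energy estimates are ill-suited to a fluid which enters and leaves a domain. The vorticity, on the other hand, solves a transport-diffusion equation whose bounds do not depend on the size of the through-flow. As in \cite{CS}, it can moreover be tested against solutions of a dual transport equation.

We apply this idea in a region where $\rho=1$, with a multipole of high order $n$ as through-flow. In a short time $\eps$, the multipole exchanges the fluid of a controlled ball with that of a ball twice as large. Its velocity is of size $e^{cn}/\eps$ in these balls, but only $e^{cn}K^{-n}/\eps$ at $K$ times their radius. An energy estimate would lose a factor $\exp(e^{cn})$. The vorticity estimate loses only $e^{cn}$, which is beaten by $K^{-n}$. We will deduce that a force can be simulated in \emph{any connected region of homogeneous fluid which meets $\cO$}, however thin it is.

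\subsection{A cloud of sources}

It remains to move the rest of the fluid. We draw filaments of homogeneous fluid out of $\cO$, up to the points of a fine lattice. At each of these points we place a small force and a small source. The forces together imitate a force distributed on the whole torus. The sources keep the inhomogeneous fluid away from the supports of the forces.

\section{A first look at the main results}

The following informal statement summarizes the paper.

\begin{Theorem}\label{rough}
For every $T>0$, every non-empty open set $\cO$ and all smooth initial data with positive density, the system \eqref{NS} can be driven in time $T$
\begin{enumerate}[(i)]
\item exactly to any smooth flow of density $1$, in particular to rest;
\item arbitrarily close to any state.
\end{enumerate}
\end{Theorem}

The precise statements are Theorems \ref{exact} and \ref{approx}. Let us compare them with earlier works.

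\begin{itemize}
\item For $\rho^{in}=1$, part (i) is due to Coron and Fursikov \cite{CF} and to Fursikov and Imanuvilov \cite{FI}. We use their result in the last step. For perfect fluids see \cite{Co,Gl}, for Navier boundary conditions see \cite{CMS}, and for degenerate controls see \cite{NR}. Global results are also known for fluids coupled to other quantities, see \cite{FI} and the recent paper \cite{TY}. There the additional unknowns do not multiply the acceleration.

\item The control of fluids of variable density is discussed by Fern\'andez-Cara in \cite{FC}. The closest result we know is that of Badra, Ervedoza and Guerrero \cite{BEG}. They prove local exact boundary controllability in two dimensions, near a trajectory which already carries every particle out of the domain. To our knowledge, Theorem \ref{rough} is the first global result, even when $d=2$.

\item Several ingredients come from elsewhere. Enlarging the set of available forces by successive limits is the saturation method of Agrachev and Sarychev \cite{AS}, used here with jumps as in \cite{GHM}. Harmonic fields were used to displace prescribed parts of a fluid by Glass and Horsin \cite{GH}. That many small balls of large total capacity can drive a viscous fluid is familiar from homogenization, see \cite{Al}. From \cite{BS} we borrow a method, but no theorem.

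\item We do not treat uncontrolled walls, we do not reach targets of non-constant density exactly, and we give no bound on the cost of the controls.
\end{itemize}

\section{Precise controllability results}

We call $(\rho,u)$ a \emph{smooth couple} if $\rho$ and $u$ are smooth on $\T^d$, with $\rho>0$ and $\div u=0$. A solution of \eqref{NS} is \emph{strong} if $\rho$ is positive and Lipschitz and $u\in L^2(0,T;H^2)\cap H^1(0,T;L^2)$.

\begin{Theorem}\label{exact}
Let $T>0$ and let $(\rho^{in},u^{in})$ be a smooth couple. Let $\hat u$ be a smooth solution on $[0,T]\times\T^d$ of the unforced Navier--Stokes equations with density $1$. Then there are $m\in L^\infty$ and $f\in L^2$, vanishing outside $(0,T)\times\cO$, and a strong solution of \eqref{NS} such that
$$\rho(T,\cdot)=1\quad\text{and}\quad u(T,\cdot)=\hat u(T,\cdot).$$
\end{Theorem}

\begin{Theorem}\label{approx}
Let $T,\eta>0$ and let $(\rho^{in},u^{in})$ and $(\rho^{f},u^{f})$ be smooth couples. Then there are controls as above and a strong solution of \eqref{NS} such that
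$$\|\rho(T,\cdot)-\rho^f\|_{L^2}+\|u(T,\cdot)-u^f\|_{L^2}\le\eta .$$
\end{Theorem}

These theorems are proved in Sections \ref{sec-exact} and \ref{sec-approx}.

\section{Reminder on smooth solutions, and reachable states}

We write $\|\cdot\|$ for the norm of $L^2(\T^d)$. All densities take their values in a fixed compact interval of $(0,\infty)$ which contains $1$ and the ranges of the data. Planar fields are regarded as fields in $\R^3$ when we write curls and cross products.

For a smooth density $\rho$ and a vector field $A$, we denote by $Q_\rho A$ the unique divergence-free field such that $\rho Q_\rho A-A$ is a gradient. The operator $Q_\rho$ is bounded on every $H^j$, and its norm on $L^2$ is at most $1/\min\rho$. We will often use
\begin{equation}\label{agmon}
\|w\|_{L^\infty}\le C\|w\|_{H^1}^{1/2}\|w\|_{H^2}^{1/2},\qquad \|w\|_{C^{0,1/2}}\le C\|w\|_{H^2}.
\end{equation}

\subsection{Classical results}

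Suppose that $\rho(\partial_tw+w\cdot\nabla w)-\Delta w+\nabla\pi=G$ and $\div w=0$. Testing with $\partial_tw$, and using the Stokes estimate and \eqref{agmon}, we get
\begin{equation}\label{H1}
\frac{d}{dt}\|w\|_{H^1}^2+c\big(\|w\|_{H^2}^2+\|\partial_tw\|^2\big)\le C\big(\|G\|^2+\|w\|_{H^1}^2+\|w\|_{H^1}^6\big).
\end{equation}
The constants depend only on the upper and lower bounds of $\rho$.

We need the theory of smooth solutions \cite{LS,CK} in the presence of lower order terms. Consider
\begin{equation}\label{general}
\begin{gathered}
\partial_t\rho+(w+U)\cdot\nabla\rho=0,\qquad \div w=0,\qquad \dot h=H,\\
\rho(\partial_tw+w\cdot\nabla w+G_1)-\Delta w+\nabla\pi=G_2 .
\end{gathered}
\end{equation}
Here $h(t)$ is finite-dimensional and $U$ is a smooth function of $(t,x,h)$. The terms $G_1,G_2$ are affine in $(w,\nabla w,\dot h)$. The term $H$ is affine in finitely many averages $\int\varphi(t,x,h)\,w\,dx$, and grows at most linearly in $h$. All coefficients are smooth.

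\begin{Proposition}\label{wp}
For smooth data with positive density, \eqref{general} has a unique smooth solution, which persists as long as $\|w\|_{H^1}$ remains bounded.
\end{Proposition}

The usual proof applies, and we only recall its steps. Local existence and uniqueness follow by iteration in $H^j$, with $j$ large. If $\|w\|_{H^1}$ is bounded, so is $\dot h$. Then \eqref{H1} bounds $\partial_tw$ and $\nabla^2w$ in $L^2L^2$, hence $\ddot h$ in $L^2$. One differentiates the momentum equation in time, tests with $\partial_tw$, and integrates by parts the terms containing $\partial_t\rho$. The additional terms are of lower order, with coefficients in $L^2_tL^\infty_x$, and one obtains $\partial_tw\in L^\infty L^2\cap L^2H^1$. Thus $w\in L^2W^{2,6}$ and $\rho$ remains Lipschitz. Higher regularity then propagates.

We also use the following result in the homogeneous case.

\begin{Theorem}[\cite{CF} for $d=2$, \cite{FI} for $d=2,3$]\label{homog}
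Theorem \ref{exact} holds, with $m=0$, when $\rho^{in}=1$.
\end{Theorem}

\subsection{States and programs}

\begin{Definition}
A \emph{state} is a triple $\Sigma=(\rho,u,Z)$, where $(\rho,u)$ is a smooth couple and $Z$ is a closed set outside which $\rho=1$. The set $P=\T^d\setminus Z$ is the \emph{fresh region}. A basic neighborhood of $\Sigma$ consists of the states such that $\|\rho'-\rho\|+\|u'-u\|_{H^1}<\eta$ and $Z'\subset\mathcal V$, where $\eta>0$ and $\mathcal V\supset Z$ is open.
\end{Definition}

In particular the states with $Z=\emptyset$ form an open set. A \emph{trajectory} is a smooth solution of \eqref{NS} with $m=0$ and an arbitrary smooth force, together with a set $Z(t)$ transported by the flow.

\begin{Lemma}\label{stab}
Let $\bar\Sigma$ be a trajectory on $[0,T]$ with force $\bar f$. Let $\Sigma_j(0)\to\bar\Sigma(0)$, and let $f_j$ be smooth with $f_j\to\bar f$ in $L^2L^2$. For $j$ large the corresponding trajectories exist on $[0,T]$, and they converge to $\bar\Sigma$ uniformly in time.
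\end{Lemma}

\begin{proof}
We drop the index $j$. The difference $w=u-\bar u$ satisfies \eqref{H1} with
$$G=f-\bar f-\rho(\bar u\cdot\nabla w+w\cdot\nabla\bar u)-(\rho-\bar\rho)(\partial_t\bar u+\bar u\cdot\nabla\bar u).$$
Moreover $\frac d{dt}\|\rho-\bar\rho\|^2\le C\|\rho-\bar\rho\|\|w\|$. By Gr\"onwall's lemma and Proposition \ref{wp}, $w\to0$ in $L^\infty H^1\cap L^2H^2$ and $\rho\to\bar\rho$ in $L^\infty L^2$. The two flows differ by at most $C\int\|w\|_{L^\infty}dt$, which gives the assertion on $Z$.
\end{proof}

The constants in this proof involve only the sup norms of $\nabla\bar\rho$, $\bar u$, $\nabla\bar u$ and $\partial_t\bar u$.

Fix a small open ball $B_*\Subset\cO$, and $\psi\in C_c^\infty(\cO;[0,1])$ equal to $1$ on $B_*$. A \emph{renewal} is the continuous map
$$(\rho,u,Z)\mapsto(\psi+(1-\psi)\rho,\ u,\ Z\setminus B_*).$$

\begin{Definition}
A \emph{program} is a finite succession of renewals and of evolutions under smooth forces supported in $\cO$. We write $\Sigma\xrightarrow{T}\Sigma'$ if every neighborhood of $\Sigma'$ can be reached from $\Sigma$ by programs of duration arbitrarily close to $T$.
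\end{Definition}

For fixed $\Sigma$, this relation is closed in $(T,\Sigma')$. It is also transitive, the durations being added. Indeed, by Lemma \ref{stab}, a program which takes $\Sigma'$ into an open set does the same for a neighborhood of $\Sigma'$.

\section{Fast potential flows}

This section is devoted to the following result.

\begin{Proposition}\label{kick}
There is an absolute constant $K\ge8$ with the following property. Let $\Sigma=(\rho_0,u_0,Z)$ be a state, and suppose that $KR<1/2$ and $\overline B(x_0,KR)\cap Z=\emptyset$. Let $\zeta\in C_c^\infty(B(x_0,4R))$ be divergence-free. Then there is a sequence of trajectories starting from $\Sigma$, with forces compactly supported in $B(x_0,2R)$, whose final states converge to $(\rho_0,u_0+\zeta,Z)$. Their durations, and the maximal displacement of the points of $Z$, tend to $0$.
\end{Proposition}

After a translation and a rescaling of the torus, we assume that $x_0=0$ and $R=1$, and we write $B_r=B(0,r)$. Let $n$ be a large integer. In this section $\Lambda$ stands for any quantity $Ce^{cn}$ in which \emph{$c$ is an absolute constant} and $C$ is independent of $n$. Thus $C$ may depend on $K$ and on the data, but $c$ may not.

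\subsection{A family of multipoles}

\begin{Lemma}\label{multi}
If $K$ exceeds an absolute constant, there are smooth vector fields $b,v$ and a smooth function $\phi$, supported in $\overline B_K$, such that:
\begin{enumerate}[(i)]
\item $\div v=0$, and $b=v=\nabla\phi$ for $1\le|x|\le K/2$;
\item the $C^5$ norms of $b,v,\phi$ are at most $\Lambda$, and at most $\Lambda K^{-n}$ on $\{|x|\ge K/2\}$;
\item the flow $\Phi_\tau$ of $b$ satisfies $\|\Phi_\tau-\mathrm{Id}\|_{C^4}\le\Lambda$ for $|\tau|\le1$;
\item for every $x\in\overline B_4$ there is $\tau\in[-1,1]$ with $|\Phi_\tau(x)|\le1$.
\end{enumerate}
\end{Lemma}

\begin{proof}
All constants in this proof are absolute.

\paragraph{Step 1. A harmonic function.}
Let $r=|x|$, $\mu=\cos\theta=x_1/r$ and $k=n+d-2$. Let $g=r^{-k}Y(\mu)$, where $Y$ is the Chebyshev ($d=2$) or Legendre ($d=3$) polynomial of degree $n$. Then $g$ is harmonic for $x\ne0$. We claim that $\nabla g\neq0$ and
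\begin{equation}\label{hess}
|\nabla^2g|\le Cn|\nabla g|/r .
\end{equation}
For $d=2$ this is clear, since $g=\operatorname{Re}(x_1+ix_2)^{-n}$.

For $d=3$ put $y(\theta)=Y(\cos\theta)$, so that $|\nabla g|=r^{-k-1}(k^2y^2+y'^2)^{1/2}$. This does not vanish, because the zeros of $Y$ are simple and lie in $(-1,1)$. In the spherical frame the non-zero entries of $r^{k+2}\nabla^2g$ are $k(k+1)y$, $-(k+1)y'$, $-ky+y'\cot\theta$, and a last diagonal entry determined by $\Delta g=0$. It suffices therefore to bound $y'\cot\theta$.

If $\sin\theta\ge1/(2n)$, it is at most $2n|y'|$. Otherwise $1-|\mu|\le1/(4n^2)$. Since $|Y(\pm1)|=1$ and $|Y'|\le n^2$, we then have $|y|\ge3/4$ and $|y'\cot\theta|\le n^2$. This proves \eqref{hess}.

Integrating \eqref{hess} from the point $e_1$, where $|\nabla g|=k$, gives $|\nabla g|\ge e^{-Cn}$ for $1\le r\le4$. We fix $\lambda=e^{c_1n}$ such that $\lambda|\nabla g|\ge21$ there. As $|Y|\le1$, the interior estimates for harmonic functions give an absolute $R_0\ge4$ such that
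\begin{equation}\label{decay}
\lambda|\nabla^jg|\le C(R_0/r)^n\qquad\text{for } r\ge1/2,\quad 0\le j\le7 .
\end{equation}

\paragraph{Step 2. Its gradient lines.}
An integral curve of $\nabla g$ stays in a half-plane bounded by the $x_1$-axis, and
$$\dot r=-kr^{-k-1}Y(\mu),\qquad \dot\mu=r^{-k-2}(1-\mu^2)Y'(\mu).$$
Hence $\mu$ is monotone and $Y(\mu)$ is non-decreasing. The radius increases while $Y<0$ and decreases while $Y>0$. Consequently the part of the curve inside any ball $\overline B_L$ has length at most $(2+\pi)L$.

\paragraph{Step 3. Truncation.}
Let $K\ge2R_0$. Let $\alpha$ be smooth and radial, with values in $[0,1]$, equal to $0$ on $B_{1/2}$ and to $1$ outside $B_1$. Put $\alpha_K=1-\alpha(\cdot/K)$ and
$$b=\lambda\alpha^n\alpha_K\nabla g,\qquad \phi=\lambda\alpha\alpha_Kg,\qquad
v_i=-\frac\lambda n\sum_j\partial_j\big(\alpha\alpha_K(x_j\partial_ig-x_i\partial_jg)\big).$$
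By antisymmetry $\div v=0$. By homogeneity $\sum_j\partial_j(x_j\partial_ig-x_i\partial_jg)=-n\partial_ig$. This gives (i), and (ii) follows from \eqref{decay}.

For (iv), follow $b$ forward if $Y\ge0$ at $x$, and backward otherwise. The curve remains in $\overline B_4$, has length less than $21$, and has speed at least $21$ until it reaches $\overline B_1$.

For (iii), we claim that
\begin{equation}\label{gradb}
|\nabla b|\le Cn|b|\mathbf 1_{B_{R_0}}+C .
\end{equation}
Outside $B_{R_0}$ this follows from \eqref{decay}. Inside, \eqref{hess} gives $|\nabla b|\le Cn|b|+Cn\alpha^{n-1}\lambda|\nabla g|$. The last term is at most $Cn|b|$ where $\alpha\ge1/(4R_0)$. Elsewhere it is at most $Cn2^{-n}$, by \eqref{decay}.

The orbits of $b$ are arcs of integral curves of $\nabla g$. Hence Step 2 and \eqref{gradb} give
$$\int_{-1}^1|\nabla b|(\Phi_\tau(x))\,d\tau\le Cn\qquad\text{for every }x.$$
Gr\"onwall's lemma along each orbit, applied successively to $D\Phi_\tau,\dots,D^4\Phi_\tau$ together with (ii), gives (iii).
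\end{proof}

\subsection{Proof of Proposition \ref{kick}}

Let $\eps=K^{-n/2}$. Let $s(t)=s_0(t/\eps)$, where $s_0\in C_c^\infty((0,1))$ is fixed and has range $[-1,1]$. Then $X_t=\Phi_{s(t)}$ is the flow of $\dot sb$, and $X_0=X_\eps=\mathrm{Id}$. We proceed in four steps.

\paragraph{Step 1. An auxiliary system.}
We look for $u=w+\dot sv$. As long as $\rho=1$ near $\overline B_K$, the momentum equation reads
$$\rho(\partial_tw+w\cdot\nabla w)+\dot s\curl w\times b-\Delta w+\nabla\pi+\mathcal R=f,$$
where
$$\mathcal R=\dot s\curl w\times(v-b)+\dot s\curl v\times(w+\dot sv)-\dot s\Delta v+\ddot s(v-\nabla\phi).$$
By Lemma \ref{multi}, $\mathcal R=\mathcal R_{in}+\mathcal R_{out}$, with $\mathcal R_{in}$ supported in $\overline B_1$ and $\mathcal R_{out}$ in $\{K/2\le|x|\le K\}$. Since $K^{-n}=\eps^2$,
\begin{equation}\label{Rout}
|\mathcal R_{out}|\le\Lambda(1+|w|+|\nabla w|).
\end{equation}
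For a force $F$ chosen below, let $(\rho,w)$ be the solution given by Proposition \ref{wp} of
\begin{equation}\label{aux1}
\begin{gathered}
\partial_t\rho+w\cdot\nabla\rho=0,\qquad\div w=0,\qquad(\rho,w)(0)=(\rho_0,u_0),\\
\rho(\partial_tw+w\cdot\nabla w)+\dot s\curl w\times b-\Delta w+\nabla\pi=F-\mathcal R_{out}.
\end{gathered}
\end{equation}
The force of the trajectory will be $f=F+\mathcal R_{in}$.

\paragraph{Step 2. The inviscid profile.}
Let $\beta\in C_c^\infty(B_2;[0,1])$ be equal to $1$ on $B_{3/2}$, and let $I(t,x)=\int_0^t\beta(X_{t'}(x))\,dt'$. By (ii) and (iv), $I(\eps,\cdot)\ge\eps/\Lambda$ on $\overline B_4$. Define $A$ and $F$ by
$$DX_t^T\,A(t,X_t)=\rho_0u_0+\frac{I(t,\cdot)}{I(\eps,\cdot)}\zeta,\qquad DX_t^T\,F(t,X_t)=\frac{\beta(X_t)}{I(\eps,\cdot)}\zeta .$$
Then $F(t,\cdot)$ is supported in the support of $\beta$, and
$$\partial_tA+\dot s\curl A\times b+\dot s\nabla(A\cdot b)=F.$$
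Let $\bar w=Q_{\rho_0}A$. Since $\rho_0=1$ on $B_K$, we have $\curl\bar w=\curl A$ there. Moreover
$$\bar w(0)=u_0,\qquad\bar w(\eps)=u_0+\zeta,\qquad\|\bar w\|_{H^2}+\eps\|\partial_t\bar w\|\le\Lambda .$$
The remainder $y=w-\bar w$ vanishes at $t=0$. With $\xi=\curl(\rho_0y)$, it satisfies
\begin{equation}\label{rem}
\rho_0\partial_ty+\dot s\,\xi\times b-\Delta y+\nabla\pi'=G,
\end{equation}
where $G=\Delta\bar w-(\rho-\rho_0)\partial_tw-\rho\,w\cdot\nabla w-\mathcal R_{out}$.

\paragraph{Step 3. \textit{A priori} bound of the vorticity.}
The curl of \eqref{rem} has the form
$$\partial_t\xi+\dot s\,(b\cdot\nabla\xi-\xi\cdot\nabla b+\xi\div b)=\sum_j\partial_j(\rho_0^{-1}\partial_j\xi+H_j),$$
with $|H_j|\le C(|y|+|\nabla y|+|G|)$. Define a symmetric matrix $M$ by
$$M(t,X_t)=(\det DX_t)\,DX_t^{-T}DX_t^{-1}.$$
When $d=2$ we extend $X_t$ by the identity in $x_3$. By (iii), $\Lambda^{-1}\le M\le\Lambda$ and $|\nabla M|\le\Lambda$.

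This weight is dual to the transport operator: with $(Db)_{ij}=\partial_jb_i$,
$$\partial_tM+\dot s\,\big(b\cdot\nabla M+M\,Db+Db^TM-M\div b\big)=0 .$$
When we test the vorticity equation with $M\xi$, all the terms containing $\dot s$ therefore cancel. We are left with
\begin{align*}
\frac12\frac d{dt}\int M\xi\cdot\xi&=-\sum_j\int(\rho_0^{-1}\partial_j\xi+H_j)\cdot\partial_j(M\xi)\\
&\le-\Lambda^{-1}\|\nabla\xi\|^2+\Lambda\big(\|y\|_{H^1}^2+\|G\|^2\big).
\end{align*}
The velocity is recovered from the div-curl estimate
$$\|y\|_{H^{j+1}}\le C\Big(\|\xi\|_{H^j}+\Big|\int\rho_0y\Big|\Big),\qquad j=0,1.$$
Integrating \eqref{rem} gives $|\int\rho_0y|\le\Lambda\|\xi\|_{L^\infty L^2}+C\|G\|_{L^1L^2}$.

On any interval $[0,t]\subset[0,\eps]$ where the solution exists, put
$$\|y\|_*=\|y\|_{L^\infty H^1}+\|y\|_{L^2H^2}+\eps^{1/2}\|\partial_ty\|_{L^2L^2}.$$
Combining the above bounds, and estimating $\partial_ty$ by testing \eqref{rem} with it, we obtain
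\begin{equation}\label{lin}
\|y\|_*\le\Lambda\big(\eps^{1/2}\|y\|_*+\|G\|_{L^2L^2}\big).
\end{equation}

\paragraph{Step 4. Choice of $K$.}
By \eqref{agmon}, $\|w\|_{L^4L^\infty}\le C\|w\|_*\le\Lambda(1+\|y\|_*)$. The displacement under the flow of $w$, and thus also $\|\rho-\rho_0\|_{L^\infty}$, is at most $C\eps^{3/4}\|w\|_*$. Moreover $\|w\cdot\nabla w\|_{L^2L^2}\le C\eps^{1/4}\|w\|_*^2$. With \eqref{Rout} and \eqref{lin}, this yields
$$\|y\|_*\le\Lambda\eps^{1/4}(1+\|y\|_*)^2 .$$
Now $\Lambda\eps^{1/4}=Ce^{cn}K^{-n/8}$. Only finitely many absolute exponents $c$ have occurred, and we fix $K$ larger than $e^{8c}$ for all of them.

By continuity and Proposition \ref{wp}, for $n$ large the solution of \eqref{aux1} exists on $[0,\eps]$, and $\|y\|_*\to0$. The displacement of $Z$ tends to $0$, so $\rho=1$ near $\overline B_K$ at all times. Hence $\rho$ and $Z$ are also transported by $u=w+\dot sv$, and we have a trajectory with force $F+\mathcal R_{in}$. Finally $u(\eps)=u_0+\zeta+y(\eps)$. \qed

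\section{Forces supported in the fresh region}

\begin{Proposition}\label{pocket}
Let $\Sigma(t)$, $t\in[0,T]$, be a trajectory whose fresh region $P(t)$ is connected and meets $\cO$ for every $t$. Suppose that the support of its force is contained in $\{(t,x):x\in P(t)\}$. Then $\Sigma(0)\xrightarrow{T}\Sigma(T)$, by programs without renewals.
\end{Proposition}

\begin{proof}
We subdivide $[0,T]$ and use transitivity. We may thus assume that there is a connected open set $D$ meeting $\cO$, such that $\overline D\subset P(t)$ for all $t$ and the force is compactly supported in $D$.

Let $\mathcal C$ be the open set of states with $Z\cap\overline D=\emptyset$. Call an open set $\mathcal U\subset D$ \emph{actuated} if the conclusion holds for every trajectory in $\mathcal C$ whose force is compactly supported in $\mathcal U$. Clearly $D\cap\cO$ is actuated. We have to prove that $D$ is.

\paragraph{Step 1. Enlarging an actuated set.}
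Suppose that $\mathcal U$ is actuated, that $B(x_0,2R)\subset\mathcal U$, and that $\overline B(x_0,KR)\subset D$ with $KR<1/2$. Let $B=B(x_0,4R)$. We show that $\mathcal U\cup B$ is actuated. By Proposition \ref{kick},
\begin{equation}\label{jump}
(\rho,u,Z)\xrightarrow{0}(\rho,u+\zeta,Z)
\end{equation}
for every state of $\mathcal C$ and every divergence-free $\zeta\in C_c^\infty(B)$.

These fields $\zeta$, the gradients of functions of $C_c^\infty(B)$ and the fields of $C_c^\infty(B(x_0,2R))$ span a dense subspace of $L^2(B)$. Indeed a field orthogonal to all of them is harmonic in $B$ and vanishes on a smaller ball. By Lemma \ref{stab}, it is thus enough to treat a trajectory $(\bar\rho,\bar u,\bar Z)$ in $\mathcal C$ with force $f_1+\zeta$. Here $f_1$ is compactly supported in $\mathcal U$, and $\zeta(t,\cdot)$ is divergence-free and compactly supported in $B$.

Let $\tau=T/J$ with $J$ large, and let $y(t)=\int_{j\tau}^t\zeta$ for $j\tau\le t<(j+1)\tau$. Since $y$ is supported in the fresh region, $(\bar\rho,\bar u-y,\bar Z)$ is a trajectory between consecutive times $j\tau$, with force $f_1+O(\tau)$. At these times its velocity makes jumps of the form \eqref{jump}.

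Consider the evolution with the same initial state, the same jumps, and force exactly $f_1$. The difference of the two velocities is continuous in time, so the proof of Lemma \ref{stab} applies with constants independent of $\tau$. Hence this evolution exists and stays in $\mathcal C$ for $\tau$ small, and its final state tends to $\bar\Sigma(T)$. We conclude by transitivity and closedness.

\paragraph{Step 2. Exhaustion of $D$.}
Consider the sets obtained from $D\cap\cO$ by finitely many such enlargements. Any two of them lie in a third, so their union $\mathcal U_\infty$ is actuated.

Suppose that $x\in D\cap\partial\mathcal U_\infty$. Take $x_0\in\mathcal U_\infty$ close to $x$, and $3R=\operatorname{dist}(x_0,\partial\mathcal U_\infty)$. Then $\overline B(x_0,2R)$ lies in one of these sets, and $\overline B(x_0,KR)\subset D$. Hence $B(x_0,4R)\subset\mathcal U_\infty$, which contradicts the choice of $R$. Since $D$ is connected, $\mathcal U_\infty=D$.
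\end{proof}

\section{Proof of Theorem \ref{exact} on exact controllability}\label{sec-exact}

We start from $(\rho^{in},u^{in},\T^d)$ and perform a renewal, so that the fresh region is $B_*$. Our aim is to reach a state with $Z=\emptyset$. Let $B'\Subset B''\Subset B_*$ be concentric balls.

\subsection{A reference motion}

Take $t_1<T/8$ so small that the unforced solution exists on $[0,3t_1]$ and keeps the center of $B_*$ inside $B_*$. Choose a smooth divergence-free field $\bar u$ on $[0,T/2]\times\T^d$, with flow $\bar X_t$, and finitely many times $\tau_j\in(3t_1,T/2)$, such that:
\begin{itemize}
\item $\bar u$ is the unforced velocity on $[0,2t_1]$;
\item $\bar u$ does not depend on $x$ for $t\ge3t_1$, and vanishes near each $\tau_j$;
\item every particle of $\bar X$ lies in $B'$ at one of the times $\tau_j$.
\end{itemize}
This is possible because finitely many translates of $B'$ cover the torus.

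Let $\bar\rho$ be transported by $\bar u$ and renewed at the times $\tau_j$. Then $(\bar\rho,\bar u)$ solves the momentum equation with a smooth force $\bar f$ which vanishes on $[0,2t_1]$. This force is not localized.

\subsection{An auxiliary system with sources and a sink}

Let $1/\delta$ be a large integer, and let $y_1,\dots,y_N$, with $N=\delta^{-d}$, be the points of $\delta\mathbb Z^d/\mathbb Z^d$. Choose a sphere $\mathcal S$ between $\partial B''$ and $\partial B_*$ which contains none of them.

Choose smooth paths $\gamma_i$ which start in $B_*$, avoid $\mathcal S$ and are pairwise distinct at each time. We take them constant near $t=0$, and equal to $y_i$ from some time before $t_1$ onwards. Such paths exist because $d\ge2$ and both sides of $\mathcal S$ are connected and meet $B_*$. Put
$$\bar z_i(t)=\bar X_t(\gamma_i(t)),\qquad c_i=\dot{\bar z}_i-\bar u(t,\bar z_i).$$
The functions $c_i$ are compactly supported in $(0,t_1)$.

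Let $\chi\in C_c^\infty(B(0,1))$ be radial, with $\int\chi=1$ and $\int|x|^2\chi=0$, and let $\chi_r=r^{-d}\chi(\cdot/r)$. For $r<\ell$ these moment conditions give a radial solution $\Gamma$ of $\Delta^2\Gamma=\chi_r-\chi_\ell$ supported in $B(0,\ell)$. Set $S_{r,\ell}=\nabla^2\Gamma-(\Delta\Gamma)\mathrm{Id}$. For a vector $F$, the field $S_{r,\ell}F$ is divergence-free and
\begin{equation}\label{stokeslet}
-\Delta(S_{r,\ell}F)=(\chi_r-\chi_\ell)F+\text{a gradient},\qquad|\nabla S_{r,\ell}|\le C(r+|x|)^{1-d}.
\end{equation}
When $d=2$ one also has $S_{r,\ell}(0)=\frac1{4\pi}\log(\ell/r)\,\mathrm{Id}$.

The parameters $\ell$, $r(t)$, $V(t)$, $\kappa(t)$ and $F_i(t)$ will be chosen below. Let $\beta=\beta_0\circ\bar X_t^{-1}$, where $\beta_0\in C_c^\infty(B')$ has integral $1$. Let $q=|\mathbb S^{d-1}|Vr^{d-1}$. Define the sink, the sources and the response to the forces by
$$v_0=-Nq\nabla\Delta^{-1}(\beta-1),\qquad v_i^s=q\nabla\Delta^{-1}(\chi_r-1),\qquad v_i^f=S_{r,\ell}F_i .$$
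Put $v_i=v_i^s+v_i^f$. For centers $z_i=\bar z_i+h_i$, set
$$v=v_0+\sum_{i=1}^Nv_i(t,x-z_i),\qquad\sigma=\div v=q\sum_{i=1}^N\big(\chi_r(x-z_i)-\beta\big).$$
In the sums below, $v_i$ is always evaluated at $x-z_i$. By Newton's theorem,
\begin{equation}\label{source}
v_i^s\cdot\frac x{|x|}\ge\frac V4-CVr^{d-1}\qquad\text{for }r\le|x|\le2r .
\end{equation}

The unknowns are $(\rho,w,h_1,\dots,h_N)$. With $u=\bar u+v+w$ and $D_t=\partial_t+u\cdot\nabla$, we solve
\begin{subequations}\label{swarm}
\begin{gather}
D_t\rho=0,\qquad\div w=0,\qquad\rho D_tu-\Delta u+\nabla p=\sum_iF_i\chi_r(x-z_i),\\
\dot h_i=\bar u(t,z_i)-\bar u(t,\bar z_i)+(\chi_r*w)(t,z_i)-\kappa h_i .\label{ode}
\end{gather}
\end{subequations}
Initially $\rho=\bar\rho$, $w=0$ and $h_i=0$. The set $Z$ is transported by $u$, and we perform renewals at the times $\tau_j$. Between these times \eqref{swarm} has the form \eqref{general}. The field $u$ is not divergence-free; this will be corrected at the end.

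By \eqref{ode}, the velocity relative to a center is
\begin{equation}\label{rel}
u-\dot z_i=\big(w-(\chi_r*w)(z_i)\big)+\Upsilon_i,\qquad\Upsilon_i=\bar u-\bar u(z_i)+v-c_i+\kappa h_i .
\end{equation}

\subsection{\textit{A priori} bounds}

Put $e=\sum_iF_i\chi_\ell(x-z_i)-\bar f$ and
$$W=|\nabla v_0|+\sum_i|\nabla v_i|,\qquad\mathcal Q=|\partial_tv_0|+|\nabla v_0|+\sum_i\big(|\partial_tv_i|+|\Upsilon_i||\nabla v_i|\big).$$

\begin{Lemma}\label{error}
Suppose that $\|v\|_{L^\infty}+\|W\|\le C_0$ on $[t',t'']$, and that
$$\mathcal E^2=\|w(t')\|_{H^1}^2+\|(\rho-\bar\rho)(t')\|^2+\int_{t'}^{t''}\big(\|e\|^2+\|v\|^2+\|\mathcal Q\|^2+\|\sigma\|_{L^1}\big)dt$$
is small enough. Then, on this interval,
$$\|w\|_{L^\infty H^1}+\|w\|_{L^2H^2}+\|w\|_{L^4L^\infty}+\|\rho-\bar\rho\|_{L^\infty L^2}\le C\mathcal E .$$
The threshold and $C$ depend only on $C_0$ and on the reference motion.
\end{Lemma}

\begin{proof}
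The fields $v_0$ and $v_i^s$ are gradients. By \eqref{stokeslet}, $w$ therefore satisfies \eqref{H1} with
$$G=e-\rho\big(D_tv+(v+w)\cdot\nabla\bar u+(\bar u+v)\cdot\nabla w\big)-(\rho-\bar\rho)(\partial_t\bar u+\bar u\cdot\nabla\bar u).$$
By \eqref{rel}, $|D_tv|\le C\mathcal Q+C\|w\|_{L^\infty}W$. The last term is absorbed by means of \eqref{agmon} and Young's inequality. Moreover
$$\frac d{dt}\|\rho-\bar\rho\|^2\le C\|\sigma\|_{L^1}+C\|\rho-\bar\rho\|(\|v\|+\|w\|),$$
and renewals do not increase $\|\rho-\bar\rho\|$. Gr\"onwall's lemma concludes the proof.
\end{proof}

The next lemma shows that the sources stay in the fresh region, however small they are.

\begin{Lemma}\label{pure}
Consider a time interval on which $V>0$, $0\le\dot r\le V/32$ and
\begin{equation}\label{out}
\Upsilon_i\cdot\frac{x-z_i}{|x-z_i|}\ge\frac V8\qquad\text{for }r\le|x-z_i|\le2r .
\end{equation}
Suppose that $\int V^{-1}\|w\|_{H^2}^2dt$ is below an absolute constant. If $\operatorname{dist}(z_i,Z)\ge2r$ initially, then $\operatorname{dist}(z_i,Z)>r$ throughout.
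\end{Lemma}

\begin{proof}
Otherwise some particle $x(t)$ goes from $|x-z_i|=2r$ at a time $t'$ to $|x-z_i|=r$ at a time $t''$, and stays in the shell in between. By \eqref{rel}, \eqref{out} and \eqref{agmon},
$$\frac d{dt}\big(|x-z_i|-2r\big)\ge\frac V{16}-Cr(t'')^{1/2}\|w\|_{H^2}\ge-Cr(t'')\frac{\|w\|_{H^2}^2}V .$$
The left-hand side has integral $-r(t'')$, which is a contradiction.
\end{proof}

\subsection{Choice of the parameters}

We use the following powers of $\delta$:
$$\begin{array}{c|cccccc}
 &a&\ell&V_\delta&\kappa_\delta&E&h_*\\\hline
d=2&\delta^{6}&\delta^{0.95}&\delta^{1.5}&\delta^{-1.5}&\delta^{1.9}&\delta^{3.01}\\
d=3&\delta^{2.5}&\delta^{0.35}&\delta^{0.48}&\delta^{-0.5}&\delta^{0.7}&\delta^{1.05}
\end{array}$$
In both cases $\ell^2+h_*/\ell\le2E$, and as $\delta\to0$,
\begin{equation}\label{param}
h_*=o(\delta),\qquad\kappa_\delta^{-3/4}E=o(h_*),\qquad a+\kappa_\delta h_*+E=o(V_\delta).
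\end{equation}
A last parameter $r_0\ll a$ is chosen after $\delta$.

\paragraph{Step 1. Placing the sources.}
On $[0,t_1]$ take $r=r_0$ and $\kappa=0$. In this step $\delta$ is fixed and $r_0\to0$. With $L=\log(\ell/r_0)$, set
$$\begin{cases}F_i=0,\quad V_0=16(1+\max_{i,t}|c_i|)&\text{if }d=3,\\ F_i=4\pi c_i/L,\quad V_0=L^{-1/2}&\text{if }d=2.\end{cases}$$
Let $V$ go monotonically from $0$ to $V_0$ on $[0,r_0]$, stay equal to $V_0$, and go monotonically to $V_\delta$ on $[t_1-r_0,t_1]$. We take $V$ smooth, with $|\dot V|\le C/r_0$.

We have \eqref{stokeslet} and
\begin{equation}\label{vs}
|\nabla^jv_i^s|\le CVr^{d-1}(r+|x|)^{1-d-j},\qquad j=0,1.
\end{equation}
Hence $\|v\|_{L^\infty}$ and $\|W\|$ are bounded, wherever the centers are.

If $d=3$, then $\|W\|=O(r_0^{1/2})$ and $\mathcal E=O(r_0^{1/2})$. If $d=2$, then $\|e\|+\|v\|+\|\mathcal Q\|=O(L^{-1/2})$ outside the two short intervals where $V$ varies. These intervals contribute $O(r_0L)$ to $\mathcal E^2$, so $\mathcal E=O(L^{-1/2})$.

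By Lemma \ref{error} the solution exists on $[0,t_1]$, and $w$, $\rho-\bar\rho$ and the $h_i$ tend to $0$. Moreover $\int_{r_0}^{t_1}V^{-1}\|w\|_{H^2}^2\to0$. In particular the centers remain separated.

We check \eqref{out} on $[r_0,t_1]$. For $d=3$ we have $\Upsilon_i=v_i^s-c_i+o(1)$ on the shell, and $|c_i|\le V/16$. For $d=2$ we have $v_i^f(t,0)=c_i$, so $\Upsilon_i=v_i^s+O(1/L)$ on the shell. In both cases \eqref{out} follows from \eqref{source}. On $[0,r_0]$ the centers stay at a fixed positive distance from $Z$.

Finally $v\to0$ uniformly near $\bar X_t(\mathcal S)$, so the flow of $u$ converges to $\bar X_t$ on $\mathcal S$. Therefore, for $r_0$ small,
\begin{equation}\label{sink}
\bar X_t(\overline{B''})\subset P(t)\qquad\text{for }0\le t\le t_1 .
\end{equation}
We fix $r_0$ so small that, in addition, $\|w\|_{H^1}+\|\rho-\bar\rho\|+\max_i|h_i|\le\delta^4$ at time $t_1$.

\paragraph{Step 2. Carrying the fluid.}
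For $t\ge t_1$ take
$$V=V_\delta,\qquad\kappa=\kappa_\delta,\qquad F_i=\delta^d\bar f(t,\bar z_i),\qquad r=r_0+(a-r_0)\vartheta(t)^2 .$$
Here $\vartheta$ is a fixed smooth non-decreasing function, equal to $0$ for $t\le t_1$ and to $1$ for $t\ge2t_1$. Thus $0\le\dot r\le C(ar)^{1/2}$, and $r=a$ whenever $F_i\neq0$. The constants are now independent of $\delta$ and $r_0$.

We work on the maximal interval where all $|h_i|\le h_*$. There the centers are $c\delta$-separated and $C\delta$-dense. For a field $g$ write $|g|_*=|g|+|\partial_tg|+|x||\nabla g|$. In each sum over $i$ we isolate the nearest center and compare the other terms with an integral.

\emph{The sources.} We have \eqref{vs} and $|v_i^s|_*\le CV(a/r)^{1/2}r^{d-1}(r+|x|)^{1-d}$. The sink and the centers other than the nearest one contribute at most $CVa^{d-1}\delta^{-d}|\log\delta|$, pointwise, to these fields and to their first derivatives. This is $o(V)$ and $o(E)$. In $L^2$, the nearest center contributes at most
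$$CV(a/\delta)^{1/2}\le CE\ \text{ to }\sum_i|v_i^s|_*,\qquad CV(a^{d-2}\delta^{-d})^{1/2}\ \text{ to }W.$$
Also $\|\sigma\|_{L^1}\le CVa^{d-1}\delta^{-d}\le CE^2$.

\emph{The forces.} We use \eqref{stokeslet} and the fact that $S_{a,\ell}$ is supported in $B(0,\ell)$. The centers other than the nearest one contribute at most $C\ell^2$ to $\sum_i|v_i^f|_*$, and at most $C\ell$ to $W$. Up to constants, the contribution of the nearest one is bounded as follows:
$$\begin{array}{c|ccc}
&|v_i^f|_*\text{ in }L^\infty&|v_i^f|_*\text{ in }L^2&\nabla v_i^f\text{ in }L^2\\\hline
d=2&\delta^2|\log\delta|&\delta^2|\log\delta|&\delta|\log\delta|^{1/2}\\
d=3&\delta^3/a=\delta^{0.5}&\delta^2&(\delta^3/a)^{1/2}=\delta^{0.25}
\end{array}$$

Altogether $\|W\|\le C\delta^{0.5}$ if $d=2$, and $\|W\|\le C\delta^{0.23}$ if $d=3$. In both cases
$$\|v\|_{L^\infty}\le CV,\qquad\Big\|\sum_i|v_i^f|\Big\|_{L^\infty}=o(V),\qquad\Big\|\sum_i|v_i|_*\Big\|+V\|W\|\le CE .$$
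Since $|\Upsilon_i|\le C(|x-z_i|+V)$, we get $\|v\|+\|\mathcal Q\|\le CE$.

\emph{The error $e$.} Replacing $z_i$ by $\bar z_i$ changes $e$ by $O(h_*/\ell)$. The resulting sum is the lattice sum of the function $y\mapsto\bar f(t,\bar X_t(y))\,\chi_\ell(x-\bar X_t(y))$, whose integral is $\chi_\ell*\bar f$. By Poisson's formula, the sum and the integral differ by $O((\delta/\ell)^j)$ for every $j$. Finally $\chi_\ell*\bar f-\bar f=O(\ell^2)$. Hence $|e|\le CE$.

Lemma \ref{error} now applies with $\mathcal E\le CE$. By \eqref{ode} and \eqref{param},
$$|h_i(t)|\le C\delta^4+C\int_{t_1}^te^{-\kappa(t-t')}\|w(t')\|_{L^\infty}dt'\le C\delta^4+C\kappa^{-3/4}E=o(h_*).$$
For $\delta$ small, the solution therefore exists and satisfies these bounds up to time $T/2$.

On the shell around $z_i$ we have $\Upsilon_i=v_i^s+o(V)$, which gives \eqref{out}. Moreover $\dot r=o(V)$ and $\int V^{-1}\|w\|_{H^2}^2\le CE^2/V\to0$. Together with Step 1, Lemma \ref{pure} on $[r_0,T/2]$ shows that $\overline B(z_i,r)\subset P(t)$ at all times.

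Since $\int_{t_1}^{T/2}\|v+w\|_{L^\infty}dt\to0$, the flow of $u$ started at time $t_1$ and its inverse are uniformly close to those of $\bar u$. This has two consequences. First, by \eqref{sink}, the support of $\beta$ remains in $P(t)$. Second, every particle lies in $B_*$ at one of the times $\tau_j$, so that
$$Z(T/2)=\emptyset .$$

\subsection{End of the proof}

The fresh region meets $B_*$ at all times. For $t\le t_1$ this follows from \eqref{sink}, and afterwards from the density of the centers. Its connectedness is therefore preserved by the renewals, as it is by the flow. It contains the supports of $\sigma$ and of the force in \eqref{swarm}.

We now remove the sources. The function $\sigma(t,\cdot)$ has zero mean. Locally in time, it is compactly supported in a fixed smooth connected open set whose closure lies in $P(t)$. Bogovskii's operator and a partition of unity in time give a field $\mathcal B$, compactly supported in $P(t)$, with $\div\mathcal B=\sigma$. This field is continuous and piecewise smooth in time, smooth in space, and vanishes at $t=0$.

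The velocity $u-\mathcal B$ is divergence-free and transports the same $\rho$ and $Z$. It solves the momentum equation with a force which is again supported in the fresh region. By Proposition \ref{pocket} on each smooth piece, and by transitivity,
$$(\rho^{in},u^{in},\T^d)\xrightarrow{T/2}\big(1,(u-\mathcal B)(T/2),\emptyset\big).$$
The condition $Z=\emptyset$ is open. Hence some program of duration less than $3T/4$ ends at a smooth state whose density is \emph{exactly} $1$. We append a short unforced evolution, and we now denote by $(\rho,u)$ the solution produced by this program.

It remains to realize its renewals by a control $m$. Let $\varrho$ be the jump of the density at a renewal time $t'$, transported by $u$ for $t\ge t'$. It stays supported in $\cO$ for a short time. Let $\theta$ decrease smoothly from $1$ to $0$ during that time, and replace $\rho$ by $\rho-\theta\varrho$. The new density is positive and has no jump at $t'$. With the same velocity it solves \eqref{NS}, with $m=-\dot\theta\varrho$ and with the force changed by $-\theta\varrho(\partial_tu+u\cdot\nabla u)$. Both are supported in $\cO$.

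Theorem \ref{homog} on the remaining time interval concludes the proof. \qed

\section{Proof of Theorem \ref{approx} on approximate controllability}\label{sec-approx}

Choose a constant vector $c$ such that every path $x+tc$, $0<t<T/4$, meets $B_*$. A large multiple of a vector with rationally independent components will do. Let $U=u^f-c$.

\paragraph{Step 1. The last impulse.}
Cut $\T^d$ into cubes of side $\delta$, and let $Z$ be the union of the concentric closed cubes of side $\delta-\delta^2$. For $\delta$ small, $P=\T^d\setminus Z$ is connected and meets $\cO$. Choose a smooth density $\rho_0$, equal to $1$ on $P$, such that $\|\rho_0-\rho^f\|\to0$ as $\delta\to0$.

Let $\phi$ be a smooth function on $\T^d$ which is affine on each cube of $Z$, with gradient equal to the value of $\rho^fU$ at the center. Then $\|\rho_0U-\nabla\phi\|_{L^2(Z)}\to0$. Take $\zeta\in C_c^\infty(P)$ close to $\rho_0U-\nabla\phi$ in $L^2(P)$. Since $Q_{\rho_0}(\rho_0U-\nabla\phi)=U$, we can fix $\delta$ and $\zeta$ so that
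$$\|\rho_0-\rho^f\|+\|c+Q_{\rho_0}\zeta-u^f\|<\eta/2 .$$

Start from $(\rho_0,c,Z)$ and apply the force $\zeta/\tau$ on $[0,\tau]$. Write $u=c+(t/\tau)Q_{\rho_0}\zeta+w$. As long as $\|w\|_{H^1}\le1$, we have $\|\rho-\rho_0\|\le C\tau$, so $w$ satisfies \eqref{H1} with $\|G\|\le C$. Hence $w\to0$ in $L^\infty H^1\cap L^2H^2$ as $\tau\to0$, and the displacement of $Z$ tends to $0$.

Proposition \ref{pocket} applies for $\tau$ small. It gives a program without renewals, of duration $\tau'<T/4$, which takes $(\rho_0,c)$ to within $\eta$ of $(\rho^f,u^f)$.

\paragraph{Step 2. Reaching $(\rho_0,c)$.}
By Theorem \ref{exact} with $\hat u=c$, we can reach $(1,c)$ at time $3T/4-\tau'$. We take this time as the new origin. On $[0,T/4]$ we set $u=c$, $f=0$ and
$$\rho(t,x+tc)=1+\frac{\int_0^t\psi(x+t'c)\,dt'}{\int_0^{T/4}\psi(x+t'c)\,dt'}\,\big(\rho_0(x+Tc/4)-1\big).$$
This solves \eqref{NS} with a control $m$ supported in $\cO$, and ends at $(\rho_0,c)$. Following it with the program of Step 1 concludes the proof. \qed

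\end{document}
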